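\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}

\newcounter{sect}
\newcounter{item}[sect]
\renewcommand{\theitem}{\arabic{sect}.\arabic{item}}
\newcommand{\heading}[1]{\stepcounter{sect}\par\bigskip\medskip\noindent{\large\bf #1}\par\nopagebreak\medskip\noindent}
\newenvironment{claim}[1]{\par\medskip\refstepcounter{item}\noindent{\bf(\theitem) #1.}\ \it}{\par\medskip}
\newenvironment{note}[1]{\par\medskip\refstepcounter{item}\noindent{\bf(\theitem) #1.}\ }{\par\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\fp}{\hfill$\Box$\par\medskip}
\newcommand{\step}[2]{\par\smallskip{\bf Step #1}: {\it #2.}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
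\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\M}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\St}{\mathcal S}
\newcommand{\tS}{\tilde S}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Irreducibility of moduli of principal bundles\\[3pt] on a surface}\\[6pt]
{\large Or, every component blows a bubble}

\bigskip\bigskip

\noindent
Stable vector bundles of given rank and determinant on a smooth projective surface have an irreducible moduli space of the expected dimension, provided that their second Chern class is large. The dimension was found in rank two by Donaldson \cite{don} and Zuo \cite{zuo}. Irreducibility is due to Gieseker and Li \cite{gl1,gl2} and to O'Grady \cite{og}, and Langer \cite{la3} carried it over to positive characteristic. For other structure groups, Balaji \cite{bal} showed over $\mathbb C$ that stable principal bundles exist when $c_2$ is large. He left irreducibility, reducedness, generic smoothness and normality as open questions. Answers have been available in special situations, such as symplectic bundles on the plane \cite{ott} and bundles on the plane framed along a line \cite{bfg}.

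We answer all four questions for the moduli of bundles on any surface, with any simply connected almost simple structure group. The characteristic may be zero or greater than $2h-2$, where $h$ is the Coxeter number. The proof examines four objects in turn:
\begin{enumerate}
\item an {\it obstructed bundle}, which is shown to be rare;
\item a {\it tree of lines} in the affine Grassmannian, which records how a family of bundles acquires a singular point, or bubble;
\item an {\it unstable curve}, that is, a curve on which a bundle is unstable, and along which it can be modified so as to produce a bubble; and
\item a {\it complete family} of bundles, which cannot be semistable on a fixed curve throughout if it is large.
\end{enumerate}

Reaching the boundary by way of an unstable curve is O'Grady's strategy. His elementary modifications are unavailable for a group like $E_8$, and we use parahoric group schemes in their place. That components should merge when enough instantons are added is an idea of Taubes \cite{tau}, also used by Gieseker and Li. Our algebraic version rests on the smoothing of combs \cite{kol,ghs}. Twice we alter a Borel reduction one simple root at a time, a device of Harder \cite{har} which is set out in Step C of the first proof in Martens--Thaddeus \cite{mt}.

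\heading{Theme: large second Chern class}%
Let $S$ be a connected smooth projective surface over an algebraically closed field $k$, and let $H$ be an ample divisor. Let $G$ be a simply connected almost simple group of dimension $r$, with Coxeter number $h$ and dual Coxeter number $h^\vee$. Fix a maximal torus and Borel subgroup $T\subset B\subset G$. Assume throughout that
$$\operatorname{char}k=0\qquad\text{or}\qquad\operatorname{char}k>2h-2 .$$
Then the Lie algebra $\g$ is simple, its Killing form is nondegenerate, and the center of $G$ is \'etale.

A {\it bundle} means a principal $G$-bundle, and stability means slope stability for $H$. Normalize $c_2$ by $c_2(\ad E)=2h^\vee c_2(E)$. If $c_2(E)=n$, then the {\it expected dimension} is
$$\delta(n):=-\chi(\ad E)=2h^\vee n-r\,\chi(\OO_S).$$
For $\beta\ge0$, let $\M_\beta(n)\subset\Bun_G(S)$ be the open substack where $c_2(E)=n$ and $\mu_{\max}(\ad E)\le\beta$. Call $E$ {\it unobstructed} if $H^2(\ad E)=0$.

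\begin{claim}{Theorem (Irreducibility)}\label{main}
For each $\beta\ge0$ there is an $n_0$ such that, for every integer $n\ge n_0$, the stack $\M_\beta(n)$ is irreducible, normal, and a local complete intersection of dimension $\delta(n)$. Its general member is unobstructed and has stable adjoint bundle.
\end{claim}

\begin{claim}{Corollary}\label{cor}
For $n\gg0$, the stack of semistable bundles with $c_2=n$ has the same properties, and the coarse moduli space of stable bundles is an irreducible normal variety of dimension $\delta(n)$. The moduli spaces for two given polarizations are birational for $n\gg0$.
\end{claim}

Both are proved in the Finale. We may and do assume that $H$ is very ample and that $k$ is uncountable. The following results are used repeatedly.

\begin{note}{Recollections}\label{facts}
\begin{enumerate}
\item[(a)] For a torsion-free sheaf on $S$, the number $h^0$ is bounded in terms of the rank and $\mu_{\max}$ \cite[3.3]{la2}. By duality, $h^2$ is bounded in terms of the rank and $\mu_{\min}$.
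\item[(b)] Torsion-free sheaves of given rank and degree, with $\mu_{\max}$ bounded above and $\chi$ bounded below, form a bounded family \cite[4.4]{la1}.
\item[(c)] A semistable bundle on a curve or on $S$ has semistable adjoint bundle \cite{rr,imp}.
\item[(d)] A $G$-torsor over the function field of a surface over an algebraically closed field is trivial \cite[1.4]{djhs}. A generically trivial $G$-torsor over a regular local ring containing $k$ is trivial \cite{fp}.
\item[(e)] A bundle on the complement of a finite set in a smooth surface extends uniquely to the surface \cite[6.13]{cts}.
\end{enumerate}
\end{note}

By (a) and (b), $\M_\beta(n)$ is of finite type and is empty for $n\ll0$. By deformation theory, each of its components has dimension at least $\delta(n)$, and it is a local complete intersection wherever equality holds.

Fix once and for all a smooth curve $C$, linearly equivalent to a multiple of $H$, with genus $g\ge2$ and $C^2-K_S\cdot C\ge4$. Call $E$ {\it $j$-good} if $H^2(\ad E(-jC))=0$. A $j$-good bundle is $(j-1)$-good, because $H^2$ vanishes on sheaves supported on a curve. Let $\GG(n)$ be the open substack of $1$-good bundles with $c_2=n$. It is smooth of dimension $\delta(n)$, and our main task is to show that it is connected for $n\gg0$.

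\begin{claim}{Lemma}\label{general}
In every component of $\GG(n)$, the general member $E$ has $\ad E|_C$ stable, and hence $\ad E$ stable. In particular, $\GG(n)$ has finitely many components and is empty for $n\ll0$.
\end{claim}

\pf Since $H^2(\ad E(-C))=0$, restriction $\GG(n)\to\Bun_G(C)$ is smooth, hence open. Apply Lemma \ref{appendix} of the Appendix. Every component therefore meets $\M_0(n)$. \fp

\heading{Variation 1: an obstructed bundle}%
By Serre duality, a bundle that is not $j$-good has $H^0(\ad E\otimes K_S(jC))\ne0$. The next theorem therefore applies to such bundles.

\begin{claim}{Theorem (Rarity of sections)}\label{rare}
Given $\beta$, $a$ and $D$, there is an $n_1$ such that, for $n\ge n_1$, the locus in $\M_\beta(n)$ where $H^0(\ad E(aH))\ne0$ has dimension at most $\delta(n)-D$.
\end{claim}

\pf Let $W$ be a reduced irreducible component of this locus with $\dim W>\delta(n)-D$. We show that $n$ is bounded. Here {\it bounded} means bounded independently of $n$ and $W$. Let $E$ be a very general point of $W$ and put $A=\ad E$. As $A$ is self-dual, its slopes lie in $[-\beta,\beta]$, so $h^1(A)-\delta(n)$ is bounded by \ref{facts}(a).

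\step{A}{Restriction to curves} We claim that $h^0(A(jH)|_\Gamma)$ is bounded whenever $j$ and the degree of the effective divisor $\Gamma$ are bounded.

First let $\Gamma$ be integral, with normalization $\nu:\tilde\Gamma\to S$. A reduction $\sigma$ of $\nu^*E$ to $B$ gives a line bundle $L_\alpha$ for each root. Put
$$d(\sigma)=\sum_{\alpha>0}\deg L_\alpha=-\deg\sigma(\g/\mathfrak b),$$
where $\sigma(\g/\mathfrak b)$ is the associated vector bundle. Fix $\nu$ and consider the stack of all pairs $(E',\sigma)$ with $E'\in\M_\beta(n)$ and $d(\sigma)=d$. Its tangent space is an extension of
$$\ker\bigl(H^1(S,\ad E')\to H^1(\tilde\Gamma,\sigma(\g/\mathfrak b))\bigr)$$
by a quotient of $H^0(\sigma(\g/\mathfrak b))$. The displayed map has cokernel of dimension at most $h^2(\ad E'(-\Gamma))$, which is bounded. So the stack has dimension at most
$$h^1(\ad E')+\chi(\sigma(\g/\mathfrak b))+\text{const}\ \le\ \delta(n)-d+\text{const}.$$
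The maps $\nu$ vary in a family of bounded dimension, and $E$ is very general in $W$. Hence $d(\sigma)$ is bounded above for all $\nu$ and all reductions $\sigma$ of $\nu^*E$.

Reductions exist \cite{ds}; choose one with $d(\sigma)$ maximal. For a simple root $\alpha$ with minimal parabolic $P_\alpha$, it is a section of a $P_\alpha/B$-bundle, with self-intersection $-\deg L_\alpha$. By Nagata \cite{nag}, this ruled surface has a section of self-intersection at most the genus $\gamma$ of $\tilde\Gamma$. If $\deg L_\alpha<-\gamma$, passing to that section would increase $d(\sigma)$. So the $\deg L_\alpha$ for simple $\alpha$ are bounded below, while a positive combination of them is bounded above. Thus $\nu^*A$ is filtered by line bundles of bounded degree.

For general $\Gamma$, filter $\OO_\Gamma$ by line bundles of bounded degree on its integral components, and pull sections back to their normalizations. The claim follows.

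\step{B}{The tangent space} At $E$ the stack $W$ is smooth, and $h^0(\ad E(jH))$ is locally constant on $W$ for each $j$. So every $\phi\in H^0(A(jH))$ extends along every tangent vector to $W$. In other words, the map
$$H^1(\ad\phi):H^1(A)\longrightarrow H^1(A(jH))$$
kills the tangent space of $W$. That space has bounded codimension in $H^1(A)$, so this map has bounded rank.

\step{C}{New sections from old} Let $j$ be bounded and $\phi\ne0$. Let $N$ and $I$ be the kernel and image of $\ad\phi:A\to A(jH)$, and let $J$ be the saturation of $I$. The slopes of $I$ are bounded, since it is a quotient of $A$ and a subsheaf of $A(jH)$. Hence the degrees, and then the slopes, of $N$, $J$ and $A(jH)/J$ are bounded too. By \ref{facts}(a), $h^2(N)$ and $h^0(A(jH)/J)$ are bounded. With Step B, this shows that $H^1(I)\to H^1(J)$ has bounded rank.

The map $H^1(I)\to H^1(I^{**})$ is surjective. The inclusion $I^{**}\subset J$ of vector bundles has determinant vanishing on a divisor $\Gamma$ of bounded degree, and $J(-\Gamma)\subset I^{**}$. So $H^1(J(-\Gamma))\to H^1(J)$ has bounded rank. Its kernel is a quotient of $H^0(J|_\Gamma)$. Since $J$ is saturated, this embeds in $H^0(A(jH)|_\Gamma)$, which is bounded by Step A. Therefore $h^1(J(-\Gamma))$ is bounded. By \ref{facts}(b), $J(-\Gamma)$ lies in a bounded family, so $J(-\Gamma+j'H)$ is globally generated for some bounded $j'\ge0$.

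Let $\mathfrak a$ be the generic fiber of $A$, a simple Lie algebra over $k(S)$. Let $\mathfrak a_j\subset\mathfrak a$ be the span of $H^0(A(jH))$. The $\mathfrak a_j$ increase with $j$, and the generic fiber of $J$ is $[\phi,\mathfrak a]$. We have thus shown that
$$[\mathfrak a_j,\mathfrak a]\subset\mathfrak a_{j+j'}.$$
If $\mathfrak a_j$ is neither $0$ nor $\mathfrak a$, it is not an ideal, so $\mathfrak a_{j+j'}$ is strictly larger.

\step{D}{Conclusion} By hypothesis $\mathfrak a_a\ne0$. Applying Step C at most $r$ times gives $\mathfrak a_j=\mathfrak a$ for a bounded $j$. So there are inclusions $A(-\Gamma)\subset\OO(-jH)^{r}\subset A$ with $\Gamma$ of bounded degree. Then $H^1(A(-\Gamma))\to H^1(A)$ has bounded rank, and by Step A it has bounded kernel. Hence $-\chi(A(-\Gamma))$ is bounded above, and by Riemann--Roch so is $n$. \fp

\heading{Variation 2: a tree of lines}%
Put $\Delta=\Spec k[[t]]$. A {\it degeneration} is a bundle $\E$ on $(S\times\Delta)\setminus X$, where $X$ is a finite subset of the closed fiber, taken as small as possible. The points of $X$ are its {\it bubbles}. Its {\it general fiber} $E_\eta$ is its restriction to the geometric generic fiber. Its {\it limit} $E_0$ is the bundle on $S$ obtained from the closed fiber by \ref{facts}(e).

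We allow finite base changes of $\Delta$. These do not alter $X$. Indeed, if $G\subset GL(V)$, then $GL(V)/G$ is affine, so $X$ is the set where the reflexive extension of $\E(V)$ fails to be locally free.

Take a general pencil in $|2H|$ and blow up its base points to obtain $f:\tS\to\PP^1$. Call the pencil {\it adapted} to a degeneration if the bubbles avoid the base points and lie on distinct smooth fibers. Given countably many degenerations, a very general pencil is adapted to all of them. Pullback to $\tS$ preserves the cohomology of the adjoint bundle and is fully faithful, so $\Bun_G(S)\to\Bun_G(\tS)$ is an open immersion.

Let $\St$ be the algebraic stack parametrizing a connected nodal curve $\Sigma$ of genus zero, a map $\Sigma\to\PP^1$ of degree one, and a bundle on $S_\Sigma=\tS\times_{\PP^1}\Sigma$. The component of $\Sigma$ mapping onto $\PP^1$ is the {\it handle}. The locus $\Sigma=\PP^1$ is the open substack $\Bun_G(\tS)$. Extend $c_2$ to a locally constant function on $\St$ by the formula $-\chi(\ad)=\delta(c_2)$.

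Let $\St^{\rm sm}$ be the smooth locus of $\St$. Its connected components are irreducible. Consequently,
\begin{quote}
$(*)$\quad distinct components of $\GG(n)$ lie in distinct components of $\St^{\rm sm}$.
\end{quote}

We use only the following points of $\St$. Let $E$ be a bundle on $S$, and let $x$ be a point on a smooth fiber $F$ of $f$. The modifications of $E|_F$ at $x$ form an affine Grassmannian $\Gr_{E,x}$, with base point $E|_F$; see \cite{fa2,zhu}. A {\it tree} at $x$ is a stable map $R\to\Gr_{E,x}$ of genus zero, with one marked point $o$, sent to the base point. It gives a bundle on $F\times R$, which we may glue to $E$ along $F\times o$. Attaching finitely many trees, on distinct smooth fibers, gives a point of $\St$ called a {\it configuration on $E$}.

Let $y$ be a coordinate on $F$ at $x$, and let $u_\theta$ be the root subgroup of the highest root. The only one-dimensional Schubert variety in $\Gr_{E,x}$ is the {\it line} $\Lambda$, the closure of the curve $z\mapsto u_\theta(z/y)$. The ample generator $\OO(1)$ has degree one on it. Its translates by $G(k[[y]])$ are indexed by the long root vectors $\xi\in(\ad E)_x$, up to scale. A tree consisting of one such translate is a {\it tooth} $(x,\xi)$. The teeth form an irreducible family. The inverse determinant of cohomology of the adjoint bundle is $\OO(2h^\vee)$, so a tree of degree $\ell$ raises $c_2$ by $\ell$.

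\begin{claim}{Lemma}\label{h2}
For a configuration on $E$, restriction $H^2(S_\Sigma,\ad)\to H^2(\tS,\ad E)$ is an isomorphism.
\end{claim}

\pf The kernel of the restriction of sheaves is a sum of terms $\ad|_{F\times R}(-F\times o)$. Over $F\setminus x$, the bundle is trivial along $R$, and $H^1(R,\OO(-o))=0$. So the first direct image of such a term on $F$ is torsion, and its $H^2$ vanishes. \fp

\begin{claim}{Lemma}\label{smooth}
Let $u$ be a configuration on $E$. Adding $N\ge h^2(\ad E)$ general teeth to $u$ gives a point of $\St^{\rm sm}$. If $E$ is unobstructed, every configuration on $E$ lies in $\St^{\rm sm}$.
\end{claim}

\pf The stack of maps $\Sigma\to\PP^1$ is smooth. Obstructions to extending the bundle lie in $\mathrm{Ob}=H^2(S_\Sigma,\ad)$, which by Lemma \ref{h2} is dual to $H^0(\tS,\ad E\otimes K_{\tS})$. This proves the second statement.

For the first, let $(x_i,\xi_i)$ be the new teeth. At the $i$th new node take coordinates $b$ on the handle and $z$ on the tooth. For $\tau\in k^N$, deform $\Sigma\to\PP^1$ over $k[\epsilon]$ by $bz=\tau_i\epsilon$ at these nodes, and trivially away from the new teeth. The obstruction to extending the bundle is a linear map $\mathrm{ob}:k^N\to\mathrm{Ob}$. It suffices to show that this is surjective, for then any obstruction over a small extension can be canceled by changing the deformation of $\Sigma$.

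Suppose that $\mathrm{ob}(\tau)=0$, and choose an extension of the bundle. Let $U\subset\PP^1$ be the complement of the attaching points. Over $U$ we obtain a first-order deformation $v\in H^1(f^{-1}U,\ad E)$ of $E$. For $\phi\in H^0(\tS,\ad E\otimes K_{\tS})$, the Killing form and the trace along the fibers turn $v$ and $\phi$ into a $1$-form $\langle v,\phi\rangle$ on $U$.

Over a neighborhood of a node of $\Sigma$, two extensions of the bundle differ by a class which is regular on the handle. So the polar part of our $1$-form can be computed from any local extension. At the trees of $u$ use the trivial one: there is no pole. Near the $i$th new node, the bundle is the modification of $E$ along a local section $y=0$ of $f$ by the loop $\exp(z\xi_i/y)$, and the same formula extends it. On the handle $z=\tau_i\epsilon/b$, so the polar part of $v$ is $\tau_i\xi_i/(by)$. The residue theorem now gives
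$$\sum_i\tau_i\,\langle\xi_i,\phi(x_i)\rangle=0\qquad\text{for all }\phi,$$
where $K_{\tS}$ is trivialized at $x_i$ by $db\wedge dy$.

The long root vectors span $\g$. So for $N\ge\dim\mathrm{Ob}$ general teeth, the functionals $\phi\mapsto\langle\xi_i,\phi(x_i)\rangle$ span $\mathrm{Ob}$. Hence $\dim\ker\mathrm{ob}\le N-\dim\mathrm{Ob}$, as required. \fp

For $M\ge c_2(u)+h^2(\ad E)$ with $M-c_2(u)$ integral, let $[u]_M$ denote the component of $\St^{\rm sm}$ reached by adding $M-c_2(u)$ general teeth to $u$. In particular this defines $[E]_M$. When $E$ is unobstructed, $[E]_{c_2(E)}$ is the component containing $E$.

\begin{claim}{Lemma}\label{constant}
In a family of configurations $u_s$ on bundles $E_s$, parametrized by $\Delta$ or by a connected scheme of finite type, $[u_s]_M$ is independent of $s$ for $M\gg0$. If all $E_s$ are unobstructed, this holds for all $M\ge c_2(u_s)$.
\end{claim}

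\pf We may assume that the base is irreducible. The space of choices of $s$ and of the added teeth is smooth over the base, with geometrically irreducible fibers, so it is irreducible. The open subset mapping to $\St^{\rm sm}$ meets every fiber by Lemma \ref{smooth}, and it maps to a single component. \fp

Thus for a component $Z$ of $\GG(n)$ and $M\ge n$ we may write $[Z]_M$.

\begin{claim}{Lemma}\label{straighten}
Any configuration on $E$ can be joined, by a connected family of configurations on $E$, to one whose trees are all teeth.
\end{claim}

\pf We follow Kim and Pandharipande \cite{kp}. A tree of degree $\ell$ lies in some Schubert variety. The trees of degree $\ell$ in that variety have a projective coarse moduli space \cite{ao}. The Iwahori subgroup acts on it through a connected solvable group of finite type. By Borel's theorem, each connected component contains a fixed point. The image of a fixed tree is an invariant curve, so it is $\Lambda$.

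The trees of degree $\ell$ in $\Lambda\cong\PP^1$ form a fiber of the evaluation $\overline M_{0,1}(\PP^1,\ell)\to\PP^1$. This fiber is connected, since the source is connected and the target is homogeneous with connected stabilizer. For $\ell=1$ we are done. For $\ell\ge2$ we may pass to a tree consisting of a contracted component carrying $\ell$ copies of $\Lambda$.

That tree is a limit of $\ell$ separate teeth. To see this, choose a local section of $f$ through $x$ and trivialize $E$ near it. Take $\ell$ sections of $\PP^1\times\Delta\to\Delta$ passing through $(f(x),0)$ in distinct directions. Blow up that point, and attach $\Lambda$ along each proper transform. \fp

\begin{claim}{Lemma}\label{resolve}
Let the pencil be adapted to a degeneration $\E$. After a finite base change, there is a map $\Delta\to\St$ whose generic point is $E_\eta$ and whose closed point is a configuration on $E_0$, with exactly one tree at each bubble. In particular, $c_2(E_\eta)-c_2(E_0)$ is an integer, at least equal to the number of bubbles.
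\end{claim}

\pf By \ref{facts}(d), we may assume after a base change that $\E$ is generically trivial. Let $x$ be a bubble on the fiber $F$. By \ref{facts}(d) again, $\E$ is trivial near the generic point of $F\times0$.

Let $\mathcal A$ be the henselization of $\PP^1\times\Delta$ at $(f(x),0)$, and let $Y$ be the pullback of $\tS$ to $\mathcal A$. This is a smooth projective curve over $\mathcal A$. The bundle $\E$ is trivial off a closed subset of $Y$ finite over $\mathcal A$, and hence off a relative effective Cartier divisor $D\ni x$. As $\mathcal A$ is henselian, $D=D_x\sqcup D'$, where $D_x$ meets $F$ only in $x$. Glue $\E$ on $Y\setminus D_x$ to the trivial bundle on $Y\setminus D'$. This gives a bundle $\E'$ on all of $Y$.

Over the punctured spectrum of $\mathcal A$, the bundle $\E$ is a modification of $\E'$ along $D_x$. It therefore defines a section of the Beilinson--Drinfeld Grassmannian of such modifications, which is ind-projective over $\mathcal A$ \cite[\S3.1]{zhu}. The closure of this section is a blow-up of $\mathcal A$ in an ideal supported at the closed point. Doing this for each bubble gives a blow-up $\Sigma'\to\PP^1\times\Delta$, together with a bundle on $\tS\times_{\PP^1}\Sigma'$. That bundle agrees with $\E$ except on the curves lying over the bubbles.

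After a base change, the inclusion of the generic fiber in $\Sigma'$ extends to a stable map $\Sigma\to\Sigma'$ over $\Delta$. Pull the bundle back. On the handle of the closed fiber it agrees with $E_0$ off a finite set, so it is $E_0$. The rest of the closed fiber consists of stable maps to the closed fibers of our Grassmannians, which are the $\Gr_{E_0,x}$. There must be a tree at each bubble, since otherwise $\E$ would extend over it. \fp

\begin{claim}{Theorem (Invariance under bubbling)}\label{invariance}
If the pencil is adapted to a degeneration, then $[E_\eta]_M=[E_0]_M$ for $M\gg0$. If $E_0$ is unobstructed, this holds for all $M\ge c_2(E_\eta)$.
\end{claim}

\pf By Lemmas \ref{resolve} and \ref{straighten}, $E_\eta$ is joined by families of configurations to $E_0$ with teeth attached. These teeth can be moved into general position. Apply Lemma \ref{constant}. If $E_0$ is unobstructed, so is $E_\eta$, by Lemma \ref{h2} and semicontinuity. \fp

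\begin{claim}{Theorem (Stable connectedness)}\label{merge}
Let $E$ be any bundle on $S$, and let $\mathbf 1$ be the trivial bundle. Then $c_2(E)$ is an integer, and there are finitely many degenerations such that, for any pencil adapted to them, $[E]_M=[\mathbf 1]_M$ for $M\gg0$.
\end{claim}

\pf Call two bundles {\it linked} if they are joined by a finite chain of degenerations, traversed in either direction. By Lemma \ref{resolve} and Theorem \ref{invariance}, it suffices to link $E$ to $\mathbf 1$.

A reduction of $E$ to $B$ at the generic point extends over the complement of a finite set $X$. It induces a $T$-bundle there, which extends to $S$. Conjugation by a regular dominant cocharacter extends to a family of endomorphisms of $B$ over $\mathbb A^1$, whose value at $0$ is the projection to $T$. It yields a bundle on $(S\setminus X)\times\mathbb A^1$, isomorphic to $E$ away from $0$. So $E$ is linked to the bundle induced by the $T$-bundle of any generic Borel reduction. By \ref{facts}(d) such a reduction exists. It remains to link the $T$-bundles to one another.

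Since $G$ is simply connected, the fundamental weights $\omega_i$ identify a $T$-bundle with a tuple of line bundles $(L_i)$. For the simple root $\alpha_i$, the associated $P_{\alpha_i}/B$-bundle is the bundle of lines in $L_i\oplus(L_i\otimes L_{\alpha_i}^{-1})$. Any sufficiently negative line bundle $L$ maps to this sum with finitely many zeros. Such a map defines a new generic Borel reduction. It replaces $L_i$ by $L$, and it leaves $L_j$ unchanged for $j\ne i$, because $\omega_j$ extends to $P_{\alpha_i}$. Two tuples differing in only one entry are therefore linked to a common third. Hence all tuples are linked. \fp

\heading{Variation 3: an unstable curve}%
We now produce a bubble from a bundle that is unstable on $C$. The idea is to pass to a neighboring vertex of the affine building along $C$, and then to return by a different route.

\begin{claim}{Theorem (Bubbles from instability)}\label{unstable}
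Let $E$ be $3$-good, and suppose that $\ad E|_C$ is not semistable. Then there is a degeneration whose general fiber lies in the same component of $\GG(c_2(E))$ as $E$, and whose limit is $1$-good with smaller $c_2$.
\end{claim}

\pf By \ref{facts}(c), $E|_C$ has a reduction $\sigma$ to a maximal parabolic $P$ with $\deg\sigma(\g/\mathfrak p)<0$. Grade $\g=\bigoplus_{j=-m}^m\g_j$ by the coefficient of the corresponding simple root, so that $\mathfrak p=\g_{\ge0}$. The characters $\det\g_m$ and $\det(\g/\mathfrak p)^*$ of $P$ are positive multiples of one fundamental weight $\omega$. So there is a $\kappa>0$ such that every reduction $\tau$ to $P$, of any bundle on $C$, satisfies
$$\deg\tau(\g/\mathfrak p)=-\kappa\deg\tau(\g_m).$$
In particular $\deg\sigma(\g_m)>0$.

\step{A}{Two group schemes} Consider the edge of the fundamental alcove that joins the origin to the vertex $\omega^\vee/m$. Bruhat--Tits theory \cite[\S4.6]{bt} attaches to this edge and this vertex smooth affine group schemes $\mathcal P\to\mathcal Q$ over $\Spec k[s]$. Both equal $G$ where $s\ne0$, and
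$$\Lie\mathcal P=s\,\g_{<0}[s]+\g_{\ge0}[s],\qquad\Lie\mathcal Q=\Lie\mathcal P+s^{-1}\g_m[s].$$
The group $\mathcal P$ is the dilatation of $G$ in $P$ at $s=0$. It is also the dilatation of $\mathcal Q$ in a parabolic subgroup $P'$ of the special fiber $\mathcal Q_0$. The projective homogeneous space $\mathcal Q_0/P'$ has dimension $q=\dim\g_m$.

All of this is equivariant for the rescaling of $s$. So it pulls back along the flat map $S\to[\mathbb A^1/\mathbb G_m]$ defined by the divisor $C$. A torsor under a dilatation is the same as a torsor under the original group together with a reduction along the divisor \cite{mrr}. Hence $(E,\sigma)$ is a $\mathcal P$-torsor on $S$, and it induces a $\mathcal Q$-torsor $Q$.

Let $\mathcal X=Q|_C/P'$, a smooth projective fiber bundle over $C$. A section $\tau$ of $\mathcal X$ is the same as a $\mathcal P$-torsor $P_\tau$ inducing $Q$. It gives a bundle $E_\tau$ on $S$, with a reduction to $P$ along $C$ that we also call $\tau$. The same construction works in families, and $E_\sigma=E$. The normal bundle of the section is
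$$N_\tau=\ad Q/\ad P_\tau=\tau(\g_m)\otimes\OO(C)|_C .$$

\step{B}{The bundles $E_\tau$} There are inclusions
$$\ad E_\tau\supset\ad P_\tau\supset\ad Q(-C)\supset\ad P_\sigma(-C)\supset\ad E(-2C),$$
with quotients supported on $C$. As $E$ is $3$-good, every $E_\tau$ is therefore $1$-good. Moreover,
$$\chi(\ad E_\tau)=\chi(\ad Q)-\chi(N_\tau)+\chi(\tau(\g/\mathfrak p))=\text{const}-(1+\kappa)\deg N_\tau .$$
So $c_2(E_\tau)$ is a strictly increasing function of $\deg N_\tau$.

\step{C}{Bend and break} By the choice of $C$,
$$\chi(N_\sigma)\ge q\,(C^2+1-g)=q\,(C^2-K_S\cdot C)/2\ge2q .$$
Hence the space of sections agreeing with $\sigma$ at a fixed point $c\in C$ has dimension at least $\chi(N_\sigma)-q\ge1$ at $\sigma$ \cite[II.1.7]{kol}. Take a nonconstant family of these through $\sigma$, parametrized by a smooth connected curve with smooth completion $V$.

The rational map $C\times V\dashrightarrow\mathcal X$ contracts $c\times V$. If it were a morphism, the rigidity lemma would make it factor through $C$. So it is undefined at some point over some $v\in V$. The limiting cycle at $v$ consists of a section $\tau$ and a nonzero effective cycle in the fibers. The relative anticanonical bundle of $\mathcal X$ is ample on the fibers, so $\deg N_\tau<\deg N_\sigma$.

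Our rational map defines a bundle on $S\times V$ minus a finite set. Completing at $v$ gives a degeneration with limit $E_\tau$. By Step B it has all the required properties. \fp

\heading{Variation 4: a complete family}%
It remains to find, in every component, either a bubble or a bundle to which Theorem \ref{unstable} applies. We need two lemmas.

\begin{claim}{Lemma}\label{langton}
Let $E$ be a bundle on $S\times\Spec k((t))$ with geometrically stable adjoint bundle. After a finite base change, $E$ extends to a degeneration whose limit has semistable adjoint bundle.
\end{claim}

\pf For the adjoint group, this follows from \ref{facts}(c) and the semistable reduction theorem of G\'omez--Langer--Schmitt--Sols \cite[\S1.2]{glss}. That theorem applies when the adjoint representation has low height, which is our hypothesis on the characteristic. It provides an extension, off a finite subset $X$ of the closed fiber, whose closed fiber is semistable.

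Let $\mu$ be the center of $G$. By purity and smooth proper base change, the groups $H^i((S\times\Delta)\setminus X,\mu)$ for $i\le2$ coincide with those of the geometric generic fiber. So the obstruction to lifting the extension to $G$ vanishes, and we can twist a lift by a $\mu$-torsor to make its general fiber $E$. \fp

\begin{claim}{Lemma}\label{theta}
Let $C'$ and $V$ be smooth projective curves. Let $\mathcal W$ be a vector bundle on $C'\times V$ with trivial determinant, and suppose that some fiber $\mathcal W_v$ is semistable. Then $c_2(\mathcal W)=0$ if and only if all the fibers are semistable and S-equivalent.
\end{claim}

\pf This is a standard consequence of Faltings's theory \cite{fa1,ses}. A vector bundle $\mathcal W_v$ is semistable if and only if $H^*(\mathcal W_v\otimes\Phi)=0$ for some vector bundle $\Phi\ne0$. Such a $\Phi$ defines a section, vanishing where the cohomology does not, of a line bundle on $V$ of degree $\operatorname{rk}\Phi\cdot c_2(\mathcal W)$. So $c_2(\mathcal W)=0$ forces all fibers to be semistable. In that situation, a power of this line bundle is pulled back from an ample one on the moduli space. \fp

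\begin{claim}{Theorem (Existence of bubbles)}\label{exist}
There is an $n_2$ such that, for $n\ge n_2$, every component $Z$ of $\GG(n)$ contains the general fiber of a degeneration whose limit is $1$-good with $c_2<n$.
\end{claim}

\pf Let $M(C)$ be the moduli space of semistable vector bundles of rank $r$ and degree $0$ on $C$. Put $D=\dim M(C)+1$. By Lemma \ref{general}, there are a smooth irreducible variety $Z_1$ and a smooth map $Z_1\to Z$ such that $\ad E|_C$ is stable for all $E$ in $Z_1$.

\step{A}{A compactification} We use a crude substitute for Li's form of the Uhlenbeck compactification \cite{li}. The adjoint bundles of the members of $\bigcup_{n'\le n}\M_0(n')$ form a bounded family. Choose $a$, depending on $n$, so large that the following hold for all $A,A'$ in this family. First, $H^1(A^*\otimes A'(-aH))=0$. Second, the restriction of $A$ to a general curve in $\Pi=|aH|$ is semistable, and is stable if $A$ is \cite[5.2, 5.4]{la1}.

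Let $U\subset\Pi$ be a nonempty affine open set of smooth curves. The relative moduli space of semistable vector bundles of rank $r$ and degree $0$ on these curves is projective over $U$ \cite[4.1]{la2}. Embed it in $U\times\PP^N$. Restricting $\ad E$ to the curves then defines a rational map $s_E:\Pi\dashrightarrow\PP^N$, which is regular on the open set $U_E\subset U$ where the restriction is semistable.

After shrinking $Z_1$, we can write $s_E$ as a tuple of coprime forms of fixed degree, depending algebraically on $E\in Z_1$. This gives a morphism $\vartheta$ from $Z_1$ to the projective space of such tuples. Let $\bar Z$ be the closure of its image.

If $\vartheta(E)=\vartheta(E')$, then $\ad E$ and $\ad E'$ are isomorphic on a general curve in $\Pi$. The isomorphism lifts to $S$ by the choice of $a$. Now the fiber of $\Bun_G\to\Bun_{GL(\g)}$ over $A=\ad E$ has tangent space $H^0(\mathcal End\,A/A)$. The Killing form makes $A$ a direct summand of $\mathcal End\,A$, and $A$ is stable, so this space has dimension at most $1$. Hence
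$$\dim\bar Z\ge\delta(n)-1 .$$

\step{B}{Limits} Consider a map $\Spec k((t))\to Z_1$ whose bundle extends to a degeneration with $\ad E_0$ semistable. Let $X$ be its set of bubbles, and let $z\in\bar Z$ be the limit of $\vartheta$. We claim that $(E_0,X)$ determines $z$ up to finitely many choices.

Scale the tuple so that it has coefficients in $k[[t]]$ and nonzero reduction $z$. Its entries then have no common divisor on the regular scheme $\Pi\times\Delta$. So they vanish simultaneously only where the rational map to $\PP^N$ that they define is not regular. This map is regular at $(C',0)$, with value $s_{E_0}(C')$, whenever $C'\in U_{E_0}$ misses $X$. Thus $z$ is the coprime tuple representing $s_{E_0}$, multiplied by a form of known degree. The irreducible factors of that form are among the finitely many that cut out a divisor in $\Pi\setminus U_{E_0}$ or a hyperplane of curves through a point of $X$. This proves the claim.

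\step{C}{Avoiding bad limits} Call $z\in\bar Z$ {\it bad} if it arises as in Step B with $E_0$ not $3$-good. Write $c_2(E_0)=n-\ell$. By Lemma \ref{resolve}, $X$ has at most $\ell$ points. Apply Theorem \ref{rare} with $\beta=0$, with $aH-K_S-3C$ effective for the integer $a$ of that theorem, and with $D+r+2$ in place of $D$. This yields an $n_1$ independent of $n$.

Automorphism groups in $\M_0$ have dimension at most $r$. So if $n-\ell\ge n_1$, the pairs $(E_0,X)$ depend on at most
$$\delta(n-\ell)-(D+r+2)+r+2\ell\ \le\ \delta(n)-D-2$$
parameters. If $n-\ell<n_1$, then $E_0$ lies in a fixed bounded family, and the pairs depend on at most $2n+\text{const}$ parameters. Since $2h^\vee\ge4$, this too is at most $\delta(n)-D-2$ once $n$ exceeds some $n_2$.

Fix a countable algebraically closed subfield of $k$ over which all our constructions are defined. Each pair $(E_0,X)$ is defined over an algebraically closed extension of transcendence degree at most $\delta(n)-D-2$, and by Step B so is $z$. The bad points therefore lie in countably many subvarieties of $\bar Z$, each of codimension greater than $D$. Cutting by very general hyperplanes, we find an irreducible projective variety $Y\subset\bar Z$ of dimension $D$ that contains no bad point and meets $\vartheta(Z_1)$ in a dense subset.

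\step{D}{Conclusion} Choose a $D$-dimensional subvariety of $Z_1$ mapping quasi-finitely to $Y$. Restriction to $C$ maps it to $M(C)$, which has dimension $D-1$. So there is a smooth connected curve $V^\circ\to Z_1$ which is constant in $M(C)$, and on which $\vartheta$ is nonconstant with values in $Y$.

Let $V$ be its smooth completion. After replacing $V$ by a finite cover, Lemma \ref{langton} provides a degeneration at each point of $V\setminus V^\circ$. All their limits are $3$-good, since $Y$ is closed and contains no bad point. If one of them has $c_2<n$, we are done.

Otherwise there are no bubbles, by Lemma \ref{resolve}, and all the limits lie in $Z$. The adjoint bundles glue to a vector bundle $\mathcal W$ on $S\times V$ with trivial determinant. Suppose that every $\mathcal W_v|_C$ were semistable. The map $V\to M(C)$ would be constant, so Lemma \ref{theta} would give $c_2(\mathcal W)\cdot(C\times V)=0$. The same would then hold for every $C'\in\Pi$, as $C'$ is numerically proportional to $C$. By Lemma \ref{theta} again, $\vartheta$ would be constant on $V^\circ$, a contradiction.

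So some $\mathcal W_v|_C$ is not semistable. Necessarily $v\notin V^\circ$, so the bundle at $v$ is a $3$-good member of $Z$. Theorem \ref{unstable} completes the proof. \fp

\heading{Finale: a single component}%
\vspace{-\baselineskip}

\begin{claim}{Proposition}\label{one}
For $n\gg0$, the stack $\GG(n)$ has at most one component.
\end{claim}

\pf By Lemma \ref{general}, the stacks $\GG(n)$ with $n<n_2$ have finitely many components altogether, say $Z_1,\dots,Z_s$. Choose a bundle in each, and take the degenerations that Theorem \ref{merge} provides for these bundles. For each component of each $\GG(n)$ with $n\ge n_2$, take also a degeneration as in Theorem \ref{exist}. Fix a pencil adapted to all of these countably many degenerations. There is then an $n_3\ge n_2$ such that $[Z_i]_M=[\mathbf 1]_M$ for all $i$ and all $M\ge n_3$.

Let $Z$ be a component of $\GG(n)$ with $n\ge n_2$. By Theorem \ref{invariance}, there is a component $Z'$ with smaller $c_2$ such that $[Z]_M=[Z']_M$ for all $M\ge n$. By induction, $[Z]_n=[Z_i]_n$ for some $i$. If $n\ge n_3$, this is $[\mathbf 1]_n$, whatever $Z$ may be. By $(*)$, there is at most one such $Z$. \fp

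\noindent{\it Proof of Theorem \ref{main}.} First, $\M_0(n)$ is nonempty for $n>h^0(K_S)$. Indeed, $n$ general points satisfy the Cayley--Bacharach condition for $K_S$. So if $I$ is their ideal sheaf, there is a locally free extension $0\to\OO\to W\to I\to0$. Extend the structure group by the homomorphism $SL_2\to G$ of the highest root. The resulting bundle has $c_2=n$. Away from the points its adjoint bundle is filtered by trivial line bundles, so it is semistable.

Every component of $\M_\beta(n)$ has dimension at least $\delta(n)$. For $n\gg0$, the complement of $\GG(n)$ in $\M_\beta(n)$ has dimension at most $\delta(n)-2$, by Theorem \ref{rare}. So $\M_\beta(n)\cap\GG(n)$ is dense in $\M_\beta(n)$, and it is irreducible by Proposition \ref{one}. Thus $\M_\beta(n)$ is irreducible of dimension $\delta(n)$, and hence a local complete intersection. It is smooth in codimension one, so it is normal by Serre's criterion. The last assertion is Lemma \ref{general}. \fp

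\noindent{\it Proof of Corollary \ref{cor}.} By \ref{facts}(c), the semistable bundles form an open substack of $\M_0(n)$. A bundle with stable adjoint bundle is stable and has a finite automorphism group. So the stable locus is nonempty, and its coarse moduli space \cite{glss}, being a quotient of a normal irreducible stack, is a normal variety of dimension $\delta(n)$.

Let $H'$ be another polarization, with corresponding curve $C'$. By Theorem \ref{rare}, for $n\gg0$ the general $H$-stable bundle satisfies $H^2(\ad E(-C'))=0$. By Lemma \ref{general} it is then $H'$-stable too. The two moduli stacks thus share a dense open substack. \fp

\begin{note}{Remark}
Some lower bound on $n$ is necessary: already in rank two, there are reducible moduli spaces on sextic surfaces \cite{ms}. Our argument gives no explicit value for $n_0$. It does not cover smaller characteristics or groups that are not simply connected. Nor does it decide whether Balaji's compactification is normal along its boundary.
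\end{note}

\heading{Appendix: the adjoint of a general bundle on a curve}%
The following fact was used in Lemma \ref{general}. We include a proof valid in all the characteristics under consideration.

\begin{claim}{Lemma}\label{appendix}
On a smooth projective curve $C$ of genus at least two, the bundles with stable adjoint bundle form a dense open substack of $\Bun_G(C)$.
\end{claim}

\pf The stack $\Bun_G(C)$ is smooth, and it is connected since $G$ is simply connected \cite{ds}. Stability is an open condition, so one example suffices.

Take a $T$-bundle of degree zero whose root line bundles $L_\alpha$ are nontrivial and pairwise nonisomorphic. Its adjoint bundle $A=(\mathfrak t\otimes\OO)\oplus\bigoplus L_\alpha$ is polystable. Choose nonzero classes $v_\alpha\in H^1(L_\alpha)$, and deform the induced $G$-bundle over $k[[t]]$ in the direction $v=\sum v_\alpha$. The general fiber has semistable adjoint bundle. Suppose that this is not stable.

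After a base change to $k[[s]]$, of ramification index $e$, a proper subbundle of degree zero extends over the closed fiber, by properness of the Quot scheme. Its limit $F\subset A$ has degree zero, so it is a direct summand. It therefore comes from a proper nonzero subspace $\mathfrak f\subset\g$, the sum of a subspace of $\mathfrak t$ and some root spaces. Near $F$, the Quot scheme of $A$ is a Grassmannian of $\mathfrak t$, as one sees by comparing tangent spaces. In particular it is smooth there.

Our deformation is trivial modulo $s^e$. The subbundle modulo $s^e$ lifts to the next order in the trivial deformation, by smoothness, and also in our deformation. The difference of the two obstructions is a nonzero multiple of the image of $v$ in $H^1(\mathcal Hom(F,A/F))$. So that image vanishes. Its component of weight $\alpha$ is $v_\alpha$ tensored with the map $\mathfrak f\to\g/\mathfrak f$ induced by the root vector of $\alpha$. Hence every root vector preserves $\mathfrak f$. The root vectors generate $\g$, so $\mathfrak f$ is an ideal, contradicting the simplicity of $\g$. \fp

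\end{document}
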